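\documentclass{amsart}

\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\var}{\mathrm{Var}}
\newcommand{\cov}{\mathrm{Cov}}
\newcommand{\sd}{\mathrm{sd}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\one}{\mathbf{1}}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}

\theoremstyle{plain}
  \newtheorem{theorem}{Theorem}
  \newtheorem{lemma}[theorem]{Lemma}
  \newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
  \newtheorem{definition}[theorem]{Definition}
  \newtheorem{remark}[theorem]{Remark}

\begin{document}
\title[Gaussian Fluctuations in Beta Ensembles]{Gaussian Fluctuations of Eigenvalues in Beta Ensembles with Arbitrary Weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

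\begin{abstract}
We consider $\beta$-ensembles on the real line, where $\beta>0$ is arbitrary and the weight is an arbitrary measure that may depend on the number of eigenvalues.

We prove that the number of eigenvalues in an interval is asymptotically normal as soon as its variance tends to infinity. The error is bounded in terms of $\beta$ and the variance alone, and the result holds jointly for several intervals. For intervals, this frees the Costin--Lebowitz--Soshnikov theorem from the determinantal hypothesis $\beta=2$. We also obtain a local limit theorem and Gaussian fluctuations of individual eigenvalues.

When the weight comes from a potential that is $C^2$ near a point of the bulk, we compute the limiting covariance. This extends the bulk theorems of Gustavsson and O'Rourke to every $\beta$, with no assumption on the number of cuts or on the edges.
\end{abstract}

\maketitle

\section{Introduction and Formulation of Results}

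The subject of this paper is the fluctuation of eigenvalue number $k$, and of the number of eigenvalues in an interval, for the one-dimensional log-gas. We first define the ensembles and recall what is known in the determinantal case.

\subsection{Beta Ensembles}

\begin{definition}[$\beta$-ensemble]
Let $\beta>0$ and $n\ge1$. A \emph{weight} is a $\sigma$-finite Borel measure $\mu$ on $\R$ for which
\begin{equation}\label{ensemble}
	\frac1Z\prod_{1\le i<j\le n}|x_i-x_j|^\beta\,\mu(\ud x_1)\cdots\mu(\ud x_n)
\end{equation}
is a probability measure for some $0<Z<\infty$. We call \eqref{ensemble} the $\beta$-ensemble with weight $\mu$. Its points, arranged so that $x_1<\dots<x_n$, are the \emph{eigenvalues}, and $\#(I)$ is the number of them in $I$.
\end{definition}

The weight $e^{-\beta x^2/2}\ud x$ with $\beta=1,2,4$ gives the Gaussian orthogonal, unitary and symplectic ensembles (GOE, GUE, GSE). Other weights give the general invariant ensembles of these three symmetry classes. We allow $\mu$ to depend on $n$, to have atoms, and to be singular.

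\subsection{The Costin--Lebowitz--Soshnikov Theorem}

For $\beta=2$ the eigenvalues form a determinantal process with a Hermitian kernel. The following theorem \cite{cl,so} therefore applies to every weight.

\begin{theorem}[Costin--Lebowitz, Soshnikov]\label{cls}
Let $\beta=2$. For any sequence of weights and Borel sets $I_n$ with $\var(\#(I_n))\to\infty$,
\[
	\frac{\#(I_n)-\E[\#(I_n)]}{\sqrt{\var(\#(I_n))}}\longrightarrow N(0,1)
\]
in distribution.
\end{theorem}

\subsection{Main Results}

Gustavsson \cite{gu} deduced from Theorem \ref{cls} that individual GUE eigenvalues have Gaussian fluctuations. O'Rourke \cite{or} carried this over to the GOE and GSE, and then to real Wigner matrices with four Gaussian moments. In place of a version of Theorem \ref{cls} for $\beta=1,4$, he used the identities of Forrester and Rains \cite{fr}, which hold only for special weights. Forrester and Lebowitz \cite{fl} proved local limit theorems for determinantal processes and for the bulk of the GSE.

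For general $\beta$, counting functions are known to be asymptotically normal in the circular and Jacobi ensembles \cite{ki}, in the $\mathrm{Sine}_\beta$ process \cite{kvv}, and for regular one-cut potentials \cite{ls,bmp}. The moment matching condition for Wigner matrices was removed in \cite{bm,ls}. For smoother statistics see \cite{jo,bl,pe,zh}, and for potentials with several cuts see \cite{sh,bg2}. These results use a special model or the regularity of the potential. To our knowledge, no analogue of Theorem \ref{cls} for general $\beta$ and general weights has been available.

We prove such an analogue for intervals. Throughout, $G$ is a standard normal variable, and $d_W(X,Y)$ is the infimum of $\E|X-Y|$ over all couplings of $X$ and $Y$. Intervals may be open, closed, half-open or unbounded.

\subsubsection{Results for Arbitrary Weights}

\begin{theorem}[Counting functions]\label{thm_clt}
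For every $\beta>0$ and $m\ge1$ there is a constant $C=C(\beta,m)$ with the following property. For any $n$, any weight, any intervals $I_1,\dots,I_m$ and any $\alpha_1,\dots,\alpha_m\in[-1,1]$, let
\[
	X=\sum_{j=1}^m\alpha_j\,\#(I_j),\qquad \sigma^2=\var(X).
\]
Then
\[
	d_W(X-\E X,\sigma G)\le C\bigl(1+\sigma^{2/3}\bigr).
\]
In particular, $(X-\E X)/\sigma\to N(0,1)$ in distribution along any sequence for which $\beta$ and $m$ are fixed and $\sigma\to\infty$.
\end{theorem}

We call a law $P$ on $\Z$ \emph{log-concave} if $P(a+1)P(b-1)\le P(a)P(b)$ for all $b\le a$.

\begin{theorem}[Local limit theorem]\label{thm_local}
For every $\beta>0$, every weight and every interval $I$, the law of $\#(I)$ is log-concave. If $\beta$ is fixed and $\sigma^2=\var(\#(I))\to\infty$, then
\[
	\sup_{k\in\Z}\left|\sigma\,\Prob[\#(I)=k]-\frac1{\sqrt{2\pi}}\exp\left(-\frac{(k-\E[\#(I)])^2}{2\sigma^2}\right)\right|\longrightarrow0 .
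\]
\end{theorem}

For individual eigenvalues, assume that $\mu$ has no atoms. Then $\cN(x)=\E[\#((-\infty,x])]$ is continuous. For $1\le k<n$, choose $\gamma_k$ with $\cN(\gamma_k)=k$, and put
\[
	\sigma_k^2=\var\bigl(\#((-\infty,\gamma_k])\bigr).
\]

\begin{theorem}[Individual eigenvalues]\label{thm_eig}
Fix $\beta>0$ and let $\mu_n$ be any sequence of weights without atoms. Let $k_i=k_i(n)$, $1\le i\le m$, be such that $\sigma_{k_i}\to\infty$. Suppose that the correlation matrix of the variables $\#((-\infty,\gamma_{k_i}])$ converges to $\Lambda$. Then
\[
	\left(\frac{\cN(x_{k_i})-k_i}{\sigma_{k_i}}\right)_{i=1}^m\longrightarrow N(0,\Lambda)
\]
in distribution.
\end{theorem}

\begin{remark}
When $m=1$, the only hypothesis in Theorem \ref{thm_eig} is $\sigma_k\to\infty$. No distinction is made between the bulk, the edge and singular points.
\end{remark}

\begin{remark}
Theorems \ref{thm_clt} and \ref{thm_local} also hold for arcs in circular $\beta$-ensembles with arbitrary weights. Indeed, the Cayley transform turns such an ensemble into one of the form \eqref{ensemble}.
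\end{remark}

\begin{remark}
Unlike Theorem \ref{cls}, our results concern intervals and not all Borel sets. We do not claim that the exponent $2/3$ is optimal. For $\beta=1$ there is a second, algebraic route to asymptotic normality, through Purbhoo's theorem \cite{pu} on total nonnegativity and stable polynomials. We do not use it.
\end{remark}

\subsubsection{Results for Locally Smooth Potentials}

To compute the variance we need a local assumption. Let $\mu_n$ be weights without atoms, let $J\subset\R$ be open, and suppose the following.
\begin{itemize}
	\item[(A1)] For some $K$ we have $\Prob[\max_i|x_i|>K]=o(n^{-2})$.
	\item[(A2)] The measure $L_n=\frac1n\sum_i\delta_{x_i}$ converges weakly in probability to a deterministic probability measure $\rho$.
	\item[(A3)] On $J$ we have $\mu_n(\ud x)=e^{-\beta nV(x)/2}\ud x$ with $V\in C^2(J)$, and $\rho$ has a continuous positive density $\rho(x)$.
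\end{itemize}

\begin{theorem}[The bulk]\label{thm_bulk}
Fix $\beta>0$ and assume \textup{(A1)--(A3)}. Uniformly for $u,v$ in compact subsets of $J$,
\begin{equation}\label{cov_formula}
	\cov\bigl(\#((-\infty,u]),\#((-\infty,v])\bigr)=\frac1{\pi^2\beta}\log\frac1{|u-v|+1/n}+o(\log n).
\end{equation}
Suppose moreover that $k_i/n\to\rho((-\infty,E_i])$ with $E_i\in J$, and that
\[
	\frac{\log(1+|k_i-k_j|)}{\log n}\longrightarrow\theta_{ij},\qquad 1\le i,j\le m.
\]
Then, with $\Lambda_{ij}=1-\theta_{ij}$,
\[
	\left(\frac{\pi\sqrt\beta\,n\rho(E_i)}{\sqrt{\log n}}\,(x_{k_i}-\gamma_{k_i})\right)_{i=1}^m\longrightarrow N(0,\Lambda)
\]
in distribution.
\end{theorem}

\begin{remark}
Conditions (A1) and (A2) hold when $\mu_n=e^{-\beta nV/2}\ud x$ on all of $\R$, with $V$ continuous and $V(x)/\log|x|\to\infty$; see \cite{jo,agz,bg1}. Theorem \ref{thm_bulk} thus covers potentials with any number of cuts, including critical ones. For quadratic $V$ its scaling and covariance are those of \cite{gu,or}. The centering is by the mean counting function, which we do not compare with $n\rho$ to order $\sqrt{\log n}$.
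\end{remark}

The proofs rest on the lattice structure of counting functions. The lattice condition for ordered eigenvalues is classical \cite{kr}. Exchanging two height functions on part of the space is Sheffield's cluster swapping \cite{she}, which he used to prove log-concavity for random surfaces. Our concentration argument imitates Maurey's \cite{ma}, with the four functions theorem as a discrete Pr\'ekopa--Leindler inequality; compare \cite{hks}. The key step is Lemma \ref{lem_coupling}, which decouples different scales at a bounded cost. It combines an exploration in the spirit of disagreement percolation \cite{vdb} with a stopping rule modelled on F.~Riesz's rising sun lemma.

\section{Limiting Distribution of a Single Eigenvalue}\label{sec_single}

This section develops the tools and proves Theorem \ref{thm_local} and the case $m=1$ of Theorems \ref{thm_clt} and \ref{thm_eig}. We write $X^\circ=X-\E X$ and $\sd(X)=\|X^\circ\|_2$. Unless we say otherwise, constants $C$ depend only on $\beta$.

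\subsection{Height Functions}\label{sec_height}

We call a weight \emph{discrete} if its support is finite, and we call the points of the support \emph{sites}. Our estimates are uniform in $\mu$, so it is enough to prove them for discrete weights.

To see this, fix $\mu$ and intervals $I_1,\dots,I_m$. Restricting $\mu$ to a large bounded set of finite measure changes \eqref{ensemble} arbitrarily little in total variation. Partition that set into finitely many pieces of small diameter, each contained in or disjoint from every $I_j$. Move the mass of each piece to one of its points in $\operatorname{supp}\mu$. By dominated convergence, the resulting ensembles approximate the joint law of the $\#(I_j)$, and also the expectation of every bounded continuous function of the eigenvalues.

\begin{definition}[Height functions]
Let $\cH$ be the set of right-continuous step functions $h:\R\to\Z$ that have exactly $n$ jumps, all of size $+1$ and all in $\operatorname{supp}\mu$. If $\mu$ is discrete and $h$ jumps at $x_1,\dots,x_n$, put
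\[
	W(h)=\prod_{i}\mu(\{x_i\})\prod_{i<j}|x_i-x_j|^\beta .
\]
\end{definition}

The value $h(-\infty)$ is an arbitrary integer, and $W(h+1)=W(h)$. In probabilistic statements, $h$ denotes the random height function $h(x)=\#((-\infty,x])$. Its law is proportional to $W$ on $\{h(-\infty)=0\}$.

For discrete $\mu$, we identify a height function with the vector of its values on the gaps between the sites. This allows us to apply the results of Appendix \ref{app_four}, with all functions extended by zero outside $\cH$.

\begin{lemma}[Exchange]\label{lem_exchange}
Let $\mu$ be discrete, let $h,g\in\cH$, and put $D=h-g$. Let $U$ be a union of connected components of $\{D>0\}$. Put $\varphi=D\one_U$ and $\psi=D-\varphi$, and suppose that $\varphi(-\infty)=\varphi(+\infty)$. Then $h-\varphi$ and $g+\varphi$ belong to $\cH$, and
\[
	W(h-\varphi)\,W(g+\varphi)=W(h)\,W(g)\exp\left(-\beta\iint\frac{\varphi(x)\psi(y)}{(x-y)^2}\,\ud x\,\ud y\right).
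\]
\end{lemma}

\begin{proof}
The function $D$ changes by at most one at each site. It therefore vanishes on the gaps adjacent to each component of $U$. Hence $\varphi$ and $\psi$ have supports at positive distance. Since $D(-\infty)=D(+\infty)$, one of these supports is bounded.

The operation exchanges the jumps of $h$ and $g$ at the sites in the closure of $U$ and leaves the other jumps alone. Each new function has $n$ jumps because $\varphi(-\infty)=\varphi(+\infty)$.

Write $f'_t$ for the jump of a function $f$ at the site $t$. The sums $h'_t+g'_t$ are preserved, so the factors $\mu(\{t\})$ cancel. For the interaction, use
\[
	h'_sh'_t+g'_sg'_t=\tfrac12(h'_s+g'_s)(h'_t+g'_t)+\tfrac12D'_sD'_t .
\]
The operation replaces $D=\psi+\varphi$ by $\psi-\varphi$. The logarithm of $W(h)W(g)$ therefore changes by
\[
	-\beta\sum_{s\ne t}\varphi'_s\psi'_t\log|s-t|=-\beta\iint\frac{\varphi(x)\psi(y)}{(x-y)^2}\,\ud x\,\ud y .
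\]
Here we integrated by parts twice, starting with the function of bounded support.
\end{proof}

Taking $U=\{D>0\}$ shows that $h\vee g$ and $h\wedge g$ belong to $\cH$, and that
\begin{equation}\label{gain}
	W(h\vee g)\,W(h\wedge g)=W(h)\,W(g)\exp\left(\beta\iint\frac{D_+(x)D_-(y)}{(x-y)^2}\,\ud x\,\ud y\right).
\end{equation}

Call a probability density $p$ \emph{admissible} if $p(x)p(y)(x-y)^2\le1$ for all $x,y$. The uniform density on an interval is admissible. So is the Poisson kernel $P_z(x)=\Im z/(\pi|x-z|^2)$ for $\Im z>0$, because $|x-y|\Im z\le|x-z||y-z|$. We write
\[
	h[p]=\int h(x)p(x)\,\ud x,\qquad h_r(u)=\frac1{2r}\int_{u-r}^{u+r}h(x)\,\ud x .
\]
Since $(h\vee g)[p]=g[p]+D_+[p]$ and $(h\wedge g)[p]=g[p]-D_-[p]$, an admissible $p$ satisfies
\begin{equation}\label{cost}
\begin{split}
	(h\vee g)[p]^2+(h\wedge g)[p]^2-h[p]^2-g[p]^2&=2D_+[p]\,D_-[p]\\
	&\le2\iint\frac{D_+(x)D_-(y)}{(x-y)^2}\,\ud x\,\ud y .
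\end{split}
\end{equation}

\subsection{Concentration and Log-Concavity}

The gain in \eqref{gain} is large enough to pay for the loss in \eqref{cost}. The next two lemmas exploit this.

\begin{lemma}[Concentration]\label{lem_conc}
Let $\mu$ be any weight and let $p$ be admissible. Suppose that $F:\cH\to\R$ satisfies
\[
	F(h+1)=F(h),\qquad |F(h)-F(g)|\le\int|h-g|\,p\,\ud x .
\]
Then $\E e^{\theta F^\circ}\le Ce^{\theta^2/\beta}$ for all real $\theta$. In particular, $\|F^\circ\|_q\le C(\beta,q)$ for every $q<\infty$.
\end{lemma}

\begin{proof}
We may assume that $\mu$ is discrete. Put $\widetilde W(h)=W(h)e^{-\beta h[p]^2/2}$. By \eqref{gain} and \eqref{cost},
\[
	\widetilde W(h)\widetilde W(g)\le\widetilde W(h\vee g)\widetilde W(h\wedge g).
\]
Also $|F(h)-F(g)|\le(h\vee g)[p]-(h\wedge g)[p]$. Theorem \ref{four} gives
\[
	\sum_{\cH}\widetilde We^{\theta F}\ \sum_{\cH}\widetilde We^{-\theta F}\le\sum_{\cH}\widetilde We^{|\theta|h[p]}\ \sum_{\cH}\widetilde We^{-|\theta|h[p]} .
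\]
In each factor, sum first over the additive constant $h(-\infty)$. For all real $a$ and $\theta$,
\[
	C^{-1}e^{\theta^2/2\beta}\le\sum_{k\in\Z}e^{-\beta(a+k)^2/2+\theta(a+k)}\le Ce^{\theta^2/2\beta}.
\]
We obtain $\E e^{\theta F}\,\E e^{-\theta F}\le Ce^{\theta^2/\beta}$. Finally, $\E e^{-\theta F}\ge e^{-\theta\E F}$ by Jensen's inequality.
\end{proof}

The lemma applies to $F=\int vh\,\ud x$ whenever $\int v\,\ud x=0$ and $|v|\le p$. Taking $p$ uniform, we get
\begin{equation}\label{one_scale}
	\bigl\|\bigl(h_r(u)-h_{r'}(u')\bigr)^\circ\bigr\|_4\le C
	\qquad\text{if }r\le r'\le2r\text{ and }|u-u'|\le3r .
\end{equation}

\begin{lemma}[Log-concavity]\label{lem_logconcave}
Let $\mu$ be discrete. Then $h(v)-h(u)$ has a log-concave law for all $u,v$. Moreover, for admissible $p$ and $q$, the variable $B=h[p]-h[q]$ satisfies
\[
	\|B^\circ\|_3\le C(1+\sd(B)).
\]
\end{lemma}

\begin{proof}
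Let $Q(j,k)$ be the total $W$-weight of $\{h\in\cH:h(v)=j,\ h(u)=k\}$. It is a constant multiple of $\Prob[h(v)-h(u)=j-k]$. For $b\le a$, identity \eqref{gain} and Theorem \ref{four} give
\begin{equation}\label{toeplitz}
	Q(a+1,0)\,Q(b,1)\le Q(a+1,1)\,Q(b,0).
\end{equation}
This is the first claim.

For the second, consider the following function on $\cH\times\R^2$:
\[
	f(h,y,y')=W(h)\exp\left(-\frac\beta4(y-h[p])^2-\frac\beta4(y'-h[q])^2\right).
\]
We claim that $f(\xi)f(\xi')\le f(\xi\vee\xi')f(\xi\wedge\xi')$, and we check this by expanding the squares. The terms $y^2$ and $y'^2$ contribute equally to both sides. The terms $yh[p]$ and $y'h[q]$ contribute at least as much to the right side, because $p,q\ge0$. The terms $h[p]^2$ and $h[q]^2$ each use at most half of the gain in \eqref{gain}, by \eqref{cost}.

Now let $Q(j,k)$ be the integral of $f$ over $\{\lfloor y\rfloor=j,\ \lfloor y'\rfloor=k\}$. Then \eqref{toeplitz} holds again by Theorem \ref{four}. Summing over $h(-\infty)$ shows that $Q(j,k)$ is a constant multiple of $\Prob[Y=j-k]$, where
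\[
	Y=\lfloor h[p]+\zeta\rfloor-\lfloor h[q]+\zeta'\rfloor
\]
and $\zeta,\zeta'$ are independent $N(0,2/\beta)$ variables, independent of $h$. So $Y$ is log-concave and $\|Y-B\|_3\le C$. Lemma \ref{lc_moment} completes the proof.
\end{proof}

\subsection{Decoupling of Scales}

The pointwise fluctuations of $h$ can be arbitrarily large. Its integrals over intervals, however, are uniformly controlled.

\begin{lemma}\label{lem_primitive}
Let $u\in\R$ and $r>0$. Define
\[
	S(h)=\sup_{I}\frac1r\left|\int_I\bigl(h^\circ(x)-h_r(u)^\circ\bigr)\,\ud x\right|,
\]
where $I$ ranges over the subintervals of $[u-2r,u+2r]$. Then $\|S(h)\|_4\le C$.
\end{lemma}

\begin{proof}
Consider a dyadic subinterval of $[u-2r,u+2r]$ of generation $j$. By \eqref{one_scale} and telescoping, the average of $h^\circ-h_r(u)^\circ$ over it has $L^4$ norm at most $C(j+1)$. The largest absolute value of the $2^j$ such averages thus has $L^4$ norm at most $C(j+1)2^{j/4}$. Up to a null set, every $I$ is a disjoint union of dyadic intervals, with at most two in each generation. Hence $\|S(h)\|_4\le C\sum_j(j+1)2^{-3j/4}$.
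\end{proof}

\begin{lemma}[Coupling]\label{lem_coupling}
Let $\mu$ be discrete, and let $u\in\R$ and $r>0$. There are two copies $h,g$ of the random height function and a variable $M\ge0$, all on one probability space, such that $\|M\|_2\le C$ and the following hold.
\begin{itemize}
	\item[(i)] Each of $h,g$ is independent of the eigenvalues of the other in $(u-r,u+r)$.
	\item[(ii)] Whenever $|y-u|\ge2r$, we have $h(y)-h_r(u)\le g(y)-g_r(u)+M$.
\end{itemize}
\end{lemma}

\begin{proof}
By translation and scaling we may take $u=0$ and $r=1$. We start from independent copies $h$ and $g$, reveal them on a suitable random interval, and resample them outside it. For $j\ge1$ put
\[
	D_j=h-g-\lceil h_1(0)-g_1(0)\rceil-4^j ,
\]
and let $\Psi_j$ be a primitive of $D_j$. The function $D_j$ is integer-valued and does not change when an integer is added to $h$ or $g$. Therefore its restriction to an open interval containing $(-1,1)$ is determined by the eigenvalues of the two copies in that interval.

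\emph{Step 1: good intervals.} Let $r_j=2-2^{-j}$ for $j\ge0$. Say that $(a,b)$ is \emph{$j$-good} if $-a,b\in[r_{j-1},r_j]$ and
\begin{equation}\label{good}
	\int_a^xD_j\le0\quad\text{and}\quad\int_x^bD_j\le0\qquad\text{for all }x\in[a,b].
\end{equation}
Let $S=S(h)+S(g)$, in the notation of Lemma \ref{lem_primitive}. Since $h-g=h^\circ-g^\circ$,
\[
	\Psi_j(y)-\Psi_j(x)\le S-4^j(y-x),\qquad-2\le x\le y\le2 .
\]
Suppose that $2^j>S$. Then $\Psi_j(y)<\Psi_j(x)$ whenever $y-x\ge2^{-j}=r_j-r_{j-1}$. So, on $[-r_j,r_j]$, the function $\Psi_j$ attains its maximum at some $a<-r_{j-1}$ and its minimum at some $b>r_{j-1}$. This interval $(a,b)$ is $j$-good.

From now on, let $j$ be the first index for which a $j$-good interval exists, and put $M=4^j+1$. Then $M\le1+4\max(1,S^2)$, so $\|M\|_2\le C$. Condition \eqref{good} is preserved under intersections and limits of intervals. Hence there is a smallest $j$-good interval, which we denote by $I=(a,b)$.

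\emph{Step 2: the stopping property.} Let $\mathfrak d$ record $j$, $I$, and the eigenvalues of both copies in $I$. It takes finitely many values. Whether an interval is good depends only on the eigenvalues inside it, and all candidate intervals of the earlier stages lie in $I$. Changing the eigenvalues outside $I$ therefore leaves $I$ good and makes no earlier or smaller interval good. So it does not change $\mathfrak d$.

It follows that, given $\mathfrak d$, the two copies are independent, and each is conditioned only on its own eigenvalues in $I$. Add integers to $h$ and $g$ so that $h(0)=0$ and $h-g=D_j$. Both functions are then determined on $I$ by $\mathfrak d$. Their conditional laws are proportional to $W$ on the finite sets $\mathcal A,\mathcal B\subset\cH$ of height functions with these respective values on $I$.

\emph{Step 3: comparison outside $I$.} Take any $h\in\mathcal A$ and $g\in\mathcal B$, and put $D=h-g$. By \eqref{good}, we have $D(a+)\le0$ and $D(b-)\le0$. So $U=\{D>0\}\setminus I$ is a union of components of $\{D>0\}$, and Lemma \ref{lem_exchange} applies. In its notation, $\psi=D$ on $I$ and $\psi\le0$ outside $I$.

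For $x>b$, the function $y\mapsto(x-y)^{-2}$ is positive and increasing on $I$. It is thus a positive mixture of indicators of intervals $(y_0,b)\subset I$. For $x<a$, it is likewise a positive mixture of indicators of intervals $(a,y_0)\subset I$. By \eqref{good},
\[
	\int\frac{\psi(y)}{(x-y)^2}\,\ud y\le0\qquad\text{for }x\in U\setminus\{a,b\}.
\]
Consequently
\[
	W(h)W(g)\le W(h-\varphi)W(g+\varphi).
\]
Here $h-\varphi\in\mathcal A$ and $g+\varphi\in\mathcal B$, and outside $I$ these functions equal $h\wedge g$ and $h\vee g$. Corollary \ref{holley}, applied to the values outside $I$, gives a coupling of the two conditional laws with $h\le g$ outside $I$.

\emph{Step 4: conclusion.} Sample $\mathfrak d$, and then sample $(h,g)$ from this coupling. In the normalization of Step 2 we have $g_1(0)-h_1(0)\le4^j+1=M$. This gives (ii), which does not depend on the additive constants. Now restore the normalization $h(-\infty)=g(-\infty)=0$. The pairs $(\mathfrak d,h)$ and $(\mathfrak d,g)$ have the same laws as for independent copies. Since $\mathfrak d$ contains the eigenvalues of both copies in $(-1,1)$, we get (i).
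\end{proof}

\begin{corollary}[Approximate independence]\label{cor_indep}
Let $\mu$ be discrete, and let $A$ be a function of the eigenvalues in $(u-r,u+r)$. Let
\[
	B=\alpha h_r(u)+\int h\,\ud\nu,
\]
where $\nu$ is a signed measure on $\{y:|y-u|\ge2r\}$, and $|\alpha|+\|\nu\|\le b$ with $\|\nu\|$ the total variation. Let $B'$ be a copy of $B$ independent of $A$. Then
\[
	d_W(A+B,A+B')\le Cb,\qquad|\cov(A,B)|\le Cb\,\sd(A).
\]
\end{corollary}

\begin{proof}
Put $B_y=h(y)-h_r(u)$. For $y$ far to the left, $B_y=-h_r(u)$. Hence $B$ is an integral of the variables $B_y$, $|y-u|\ge2r$, against a signed measure of total variation at most $2b$.

Use the coupling of Lemma \ref{lem_coupling}, and define $B'_y$ and $B'$ from $g$. Then $B'$ is independent of $A$. Since $B_y-B'_y\le M$ and $\E[B_y-B'_y]=0$, we have $\E|B_y-B'_y|\le2\E M$. This proves the first bound.

Let $\omega,\omega'$ be the eigenvalues of $h,g$ in $(u-r,u+r)$, and put $e(\omega)=\E[B_y^\circ\mid\omega]$. By (i) and (ii),
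\[
	e(\omega)=\E[B_y-B'_y\mid\omega]\le\E[M\mid\omega],\qquad
	e(\omega')=\E[B'_y-B_y\mid\omega']\ge-\E[M\mid\omega'].
\]
As $\omega$ and $\omega'$ have the same law, $\|e(\omega)\|_2\le2\|M\|_2$. The second bound follows from $\cov(A,B_y)=\E[A^\circ e(\omega)]$.
\end{proof}

\subsection{A Central Limit Theorem}

We measure the distance from normality by
\[
	\delta(X)=d_W\bigl(X^\circ,\sd(X)\,G\bigr).
\]
Note that
\begin{equation}\label{delta_lip}
	\delta(X)\le\delta(X')+2\,\sd(X-X').
\end{equation}
The next lemma shows that enlarging an averaging interval removes an almost Gaussian term.

\begin{lemma}\label{lem_grow}
Let $\mu$ be discrete and let $0<r\le r'$. Let $\nu$ be a signed measure on $\{y:|y-u|\ge2r'\}$, with $|\alpha|+\|\nu\|\le b$. Put
\[
	X=\alpha h_r(u)+\int h\,\ud\nu,\qquad X'=\alpha h_{r'}(u)+\int h\,\ud\nu,\qquad\sigma=\sd(X).
\]
Then, with $C=C(\beta,b)$,
\[
	\delta(X)\le\delta(X')+C\bigl(1+\sigma^{2/3}\bigr),\qquad\sd(X')\le C(1+\sigma).
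\]
\end{lemma}

\begin{proof}
Let $\tau=C_0+\sigma^{2/3}$, where $C_0=C_0(\beta,b)\ge1$ is large. The map $s\mapsto h_s(u)$ is uniformly continuous from $[r,r']$ to $L^2$. We can therefore choose $r=s_0\le s_1\le\dots\le s_\ell=r'$ so that the variables
\[
	A_i=\alpha\bigl(h_{s_{i-1}}(u)-h_{s_i}(u)\bigr)
\]
satisfy $\sd(A_i)=\tau$ for $i<\ell$ and $\sd(A_\ell)\le\tau$.

Put $X_i=\alpha h_{s_i}(u)+\int h\,\ud\nu$, so that $X_{i-1}=A_i+X_i$. The variable $A_i$ depends only on the eigenvalues in $(u-s_i,u+s_i)$. Thus Corollary \ref{cor_indep} applies to each pair $(A_i,X_i)$. Let $\widetilde A_1,\dots,\widetilde A_\ell,\widetilde X'$ be independent copies of $A_1^\circ,\dots,A_\ell^\circ,(X')^\circ$, and let $v=\sum_i\var(A_i)$. Adding an independent variable to both arguments does not increase $d_W$. Hence
\begin{equation}\label{peel}
	d_W\Bigl(X^\circ,\ \sum_i\widetilde A_i+\widetilde X'\Bigr)\le C_1\ell,\qquad
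	\bigl|\sigma^2-v-\var(X')\bigr|\le C_1\ell\tau ,
\end{equation}
where $C_1$ does not depend on $C_0$.

Take $C_0\ge2C_1$. Since $v\ge(\ell-1)\tau^2$, the second bound gives
\[
	\ell\le2+2\sigma^2/\tau^2\le2\tau .
\]
Therefore $\bigl|\sigma-\sqrt{v+\var(X')}\bigr|\le C\tau$. In particular, $\sd(X')\le C(1+\sigma)$.

By Lemma \ref{lem_logconcave}, $\E|\widetilde A_i|^3\le C\tau^3$. If $\ell\ge2$, Theorem \ref{berry} gives
\[
	d_W\Bigl(\sum_i\widetilde A_i,\sqrt v\,G\Bigr)\le\frac{C\ell\tau^3}{(\ell-1)\tau^2}\le C\tau .
\]
If $\ell=1$, this distance is trivially at most $2\tau$. In \eqref{peel}, replace $\sum_i\widetilde A_i$ and $\widetilde X'$ by independent normal variables, and then correct the variance. This yields $\delta(X)\le\delta(X')+C\tau$.
\end{proof}

\subsection{Proof of Main Results}

\begin{proof}[Proof of Theorem \ref{thm_clt} for $m=1$]
By homogeneity of $\delta$ we may take $\alpha_1=1$. By Section \ref{sec_height} we may take $\mu$ discrete. We may then move the endpoints of the interval so that they are not sites.

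First let $X=h(u)$. For small $r$ we have $X=h_r(u)$. As $r'\to\infty$, we have $h_{r'}(u)\to n/2$ uniformly in the eigenvalues, so $\delta(h_{r'}(u))\to0$. Lemma \ref{lem_grow} with $\nu=0$ gives the result for half-lines.

The map $x\mapsto x'=1/(x-u)$ sends a bounded interval $(u,v)$ onto a half-line. Since $|x-y|=|x'-y'|\,|x-u|\,|y-u|$, it sends our ensemble to a $\beta$-ensemble with another discrete weight. So the result holds for all intervals.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_local}]
Lemma \ref{lem_logconcave} gives log-concavity for discrete weights, and the defining inequalities pass to the limit. The local limit theorem follows from the case $m=1$ of Theorem \ref{thm_clt} and Theorem \ref{bender}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_eig} for $m=1$]
Write $\gamma=\gamma_k$ and $\sigma=\sigma_k$. We know that $(h(\gamma)-k)/\sigma\to N(0,1)$. Since $0\le h\le n$, both $k/\sigma$ and $(n-k)/\sigma$ must tend to infinity. Fix $\xi\in\R$. For large $n$, let $y$ be the largest solution of $\cN(y)=k+\xi\sigma$. Then
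\begin{equation}\label{inversion}
	\{\cN(x_k)\le k+\xi\sigma\}=\{x_k\le y\}=\{h(y)\ge k\}.
\end{equation}

The variable $Y=|h(y)-h(\gamma)|$ counts the eigenvalues in an interval and has mean $|\xi|\sigma$. We claim that $\sd(Y)=o(\sigma)$. If not, then $\sd(Y)\ge\varepsilon\sigma\to\infty$ along a subsequence. On this subsequence, $Y^\circ/\sd(Y)$ would be bounded below by $-|\xi|/\varepsilon$ and also asymptotically normal, which is impossible. Therefore
\begin{equation}\label{shift}
	\frac{h(y)-k}\sigma-\frac{h(\gamma)^\circ}\sigma\longrightarrow\xi\qquad\text{in }L^2.
\end{equation}
So the probability of \eqref{inversion} tends to $\Prob[G\ge-\xi]=\Prob[G\le\xi]$.
\end{proof}

\section{Joint Limiting Distribution of Several Eigenvalues}

\subsection{A Multidimensional Central Limit Theorem}

For several points, we enlarge all the averaging intervals together and merge two of them when they come close.

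\begin{lemma}\label{lem_multi}
Let $\mu$ be discrete and let $X=\sum_{j=1}^d\alpha_jh_r(u_j)$. Suppose that $\sum_j|\alpha_j|\le b$ and that $|u_i-u_j|\ge3r$ for $i\ne j$. Then
\[
	\delta(X)\le C(\beta,b,d)\bigl(1+\sd(X)^{2/3}\bigr).
\]
\end{lemma}

\begin{proof}
We use induction on $d$. For $d=1$, let $r'\to\infty$ in Lemma \ref{lem_grow}.

For $d\ge2$, relabel the points so that $u_1,u_2$ is a closest pair, and put $r'=|u_1-u_2|/3\ge r$. Replace $h_r(u_j)$ by $h_{r'}(u_j)$ for one $j$ at a time. At each step, the other averaging intervals lie in $\{|y-u_j|\ge2r'\}$, so Lemma \ref{lem_grow} applies. The resulting variable $X'$ satisfies
\[
	\delta(X)\le\delta(X')+C\bigl(1+\sd(X)^{2/3}\bigr),\qquad\sd(X')\le C(1+\sd(X)).
\]
Let $X''$ be obtained from $X'$ by replacing $h_{r'}(u_2)$ with $h_{r'}(u_1)$. By \eqref{one_scale}, $\sd(X'-X'')\le Cb$. The variable $X''$ satisfies the hypotheses with $d-1$ points and radius $r'$. We conclude by \eqref{delta_lip}.
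\end{proof}

\subsection{Calculations for Locally Smooth Potentials}

In this subsection we assume (A1)--(A3). Constants may now depend on $K$, $V$ and the compact subset of $J$ under consideration. We restrict $\mu_n$ to $[-K,K]$. By (A1), this changes the means and covariances of all counts by $o(1)$.

Suppose that $h,g\in\cH$ jump at $x_1<\dots<x_n$ and $y_1<\dots<y_n$. Whatever their additive constants are,
\[
	\sum_i|x_i-y_i|\le\int_{-2K}^{2K}|h-g|\,\ud x .
\]
So Lemma \ref{lem_conc} gives
\begin{equation}\label{global}
	\sd(F)\le C\quad\text{for symmetric $F$ on $[-K,K]^n$ with }|\partial_iF|\le1 .
\end{equation}
This applies to $h_r(u)$ when $r\ge1$. Together with \eqref{one_scale}, it gives
\begin{equation}\label{crude}
	\sd(h_r(u))\le C\log(2+1/r)\qquad\text{for all }r>0.
\end{equation}

Let $s(z)=\int(x-z)^{-1}L_n(\ud x)$ and $\eta=|\Im z|$. Since $ns(z)=\int h(x)(x-z)^{-2}\ud x$, Lemma \ref{lem_conc} with a Poisson kernel gives
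\begin{equation}\label{stieltjes}
	\|ns(z)^\circ\|_4\le C/\eta,\qquad\|ns'(z)^\circ\|_4\le C/\eta^2 .
\end{equation}
We combine these bounds with the standard loop equation \cite{jo}.

\begin{lemma}\label{lem_meso}
Let $u=u(n)\to E\in J$, and let $r=r(n)\to0$ with $nr\to\infty$.
\begin{itemize}
	\item[(i)] We have $\Im\E s(u+ir)\to\pi\rho(E)$. For each fixed $\xi\in\R$,
	\[
		\cN(u+\xi r)-\cN(u)=nr\bigl(\rho(E)\xi+o(1)\bigr).
	\]
	\item[(ii)] For each fixed $\kappa\ge3$,
	\[
		\limsup_{n\to\infty}\left|\var\bigl(h_r(u)-h_{\kappa r}(u)\bigr)-\frac{\log\kappa}{\pi^2\beta}\right|\le C(\beta)\sqrt{\log\kappa}.
	\]
\end{itemize}
\end{lemma}

\begin{proof}
Fix $\chi\in C_c^\infty(J)$ equal to one near $E$, and put $U=\chi V'$. For $z$ in the upper half-plane near $E$, define
\[
	f_z(x)=\frac{\chi(x)}{x-z},\qquad q_z(x)=\frac{1-\chi(x)}{x-z},\qquad w_z(x)=\frac{U(x)-U(\Re z)}{x-z},
\]
and
\[
	R_z=\iint\frac{q_z(x)-q_z(y)}{x-y}\,L_n(\ud x)L_n(\ud y)+\int w_z\,\ud L_n .
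\]
Integrate by parts in \eqref{ensemble} along the vector field $\sum_if_z(x_i)\partial_i$, which moves only the eigenvalues in $J$. For smooth $F$ this gives
\begin{equation}\label{loop}
\begin{split}
	\frac{\beta n^2}2\,\E\Bigl[F\bigl(s(z)^2&+U(\Re z)s(z)+R_z\bigr)\Bigr]\\
	&=\E\Bigl[\Bigl(1-\frac\beta2\Bigr)F\sum_if_z'(x_i)+\sum_if_z(x_i)\partial_iF\Bigr].
\end{split}
\end{equation}
The derivatives of $q_z$ are bounded uniformly in $z$. Moreover, $\sum_if'_z(x_i)=-ns'(z)-\sum_iq_z'(x_i)$.

We first show that
\begin{equation}\label{R_bound}
	\sd(nR_z)\le C\log^2(1/\eta).
\end{equation}
The double integral contributes $O(1)$ by \eqref{global}. Up to a constant, $\sum_iw_z(x_i)$ equals $-\int_{-K}^Kw_z'h\,\ud x$, and $|w'_z(x)|\le C/|x-z|$. Split $w_z'\one_{[-K,K]}$ into $O(\log(1/\eta))$ pieces $v_j$ with $|v_j|\le Cp_j$, where $p_j$ is the uniform density on $\{|x-\Re z|\le2^j\eta\}$. Then
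\[
	\int v_jh=\int v_j\,(h-h[p_j])+h[p_j]\int v_j .
\]
The first term has bounded standard deviation by Lemma \ref{lem_conc}, and \eqref{crude} applies to the second. This proves \eqref{R_bound}.

\emph{The mean.} Let $z=z(n)\to E$ with $n\eta\to\infty$. The functions $w_z$ are uniformly bounded, and they converge uniformly outside every neighborhood of $E$. Since $\rho$ has no atom at $E$, condition (A2) shows that $\E R_z$ tends to a real number $R_0$ that does not depend on the sequence $z(n)$. Take $F=1$ in \eqref{loop}, and use \eqref{stieltjes} and $|s'|\le\Im s/\eta$. We get
\[
	(\E s(z))^2+U(\Re z)\,\E s(z)+\E R_z=O\left(\frac{1+|\E s(z)|}{n\eta}\right).
\]
Hence $\E s(z)$ is bounded, and its limit points are roots of $y^2+U(E)y+R_0$.

If $z=E+i\eta$ and $\eta\to0$ slowly enough, then $\Im\E s(z)\to\pi\rho(E)$ by (A2) and (A3). The two roots are therefore
\[
	s_\pm=-\tfrac12U(E)\pm i\pi\rho(E).
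\]
As $\Im\E s(z)>0$, we conclude that $\E s(z)\to s_+$ along every sequence as above. Thus $\E s(u+r\zeta)\to s_\pm$ locally uniformly in $\pm\Im\zeta>0$. Stieltjes inversion, applied to the rescaled measures $r^{-1}\E L_n(u+r\,\cdot\,)$, gives (i).

\emph{The variance.} Let $z=u+r\zeta$ and $z'=u+r\zeta'$, where $\Im\zeta>0$ and $\Im\zeta'\ne0$ are fixed. Take $F=ns(z')^\circ$ in \eqref{loop} and multiply by $2r^2/(\beta n)$. By \eqref{global} and \eqref{stieltjes}, the terms containing $(s(z)^\circ)^2$ and $\sum_if_z'(x_i)$ are $O(1/(nr))$. By \eqref{R_bound}, the term containing $R_z$ is $O(r\log^2r)$. Finally, $q_z$ vanishes near $E$. What remains is
\[
	\bigl(2\E s(z)+U(\Re z)\bigr)\,r^2\,\E\bigl[ns(z)^\circ\,ns(z')^\circ\bigr]
	=-\frac2\beta\,\frac{\partial}{\partial\zeta'}\,\frac{\E s(z)-\E s(z')}{\zeta-\zeta'}+o(1).
\]
The first factor on the left tends to $2\pi i\rho(E)=s_+-s_-$. Therefore
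\[
	r^2\,\E\bigl[ns(z)^\circ\,ns(z')^\circ\bigr]\longrightarrow
	\begin{cases}
		0,&\Im\zeta'>0,\\[2pt]
		-\dfrac2{\beta(\zeta-\zeta')^2},&\Im\zeta'<0.
	\end{cases}
\]
Now $\partial_\eta h[P_{u+i\eta}]=\frac n\pi\Re s(u+i\eta)$. By \eqref{stieltjes} and dominated convergence,
\[
	\var\bigl(h[P_{u+ir}]-h[P_{u+i\kappa r}]\bigr)\longrightarrow\frac1{\pi^2\beta}\int_1^\kappa\!\!\int_1^\kappa\frac{\ud a\,\ud b}{(a+b)^2}=\frac1{\pi^2\beta}\log\frac{(1+\kappa)^2}{4\kappa}.
\]
The uniform density on $(u-t,u+t)$ is at most $\pi P_{u+it}$. So Lemma \ref{lem_conc} gives $\sd(h[P_{u+it}]-h_t(u))\le C(\beta)$ for every $t>0$, and (ii) follows.
\end{proof}

By passing to subsequences, we see that the estimates of Lemma \ref{lem_meso} are uniform for $u$ in a compact subset of $J$ and $\omega/n\le r\le1/\omega$, for any sequence $\omega=\omega(n)\to\infty$.

\subsection{Proof of Main Results}

\begin{proof}[Proof of Theorem \ref{thm_clt}]
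We may assume that $\mu$ is discrete. Then $X=\sum_{j=1}^d\alpha_j'h(u_j)$, where $d\le2m$, $\sum_j|\alpha'_j|\le2m$, and the $u_j$ are distinct points that are not sites. For small $r$ we have $h(u_j)=h_r(u_j)$ for all $j$. Lemma \ref{lem_multi} gives the result.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_eig}]
Fix $t\in\R^m\setminus\{0\}$. Put
\[
	X=\sum_it_i\,\frac{h(\gamma_{k_i})}{\sigma_{k_i}},\qquad a=\max_i\frac{|t_i|}{\sigma_{k_i}}.
\]
Then $a\to0$ and $\var(X)\to t^T\Lambda t$. Theorem \ref{thm_clt}, applied to $X/a$, gives
\[
	\delta(X)\le C\bigl(a+a^{1/3}\sd(X)^{2/3}\bigr)\longrightarrow0 .
\]
By the Cram\'er--Wold theorem, $(h(\gamma_{k_i})^\circ/\sigma_{k_i})_{i=1}^m\to N(0,\Lambda)$. Now apply \eqref{inversion} and \eqref{shift} in each coordinate, and use the symmetry of $N(0,\Lambda)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_bulk}]
Fix $\kappa\ge3$. Put $\omega=(\log n)^{1/4}$ and $r_i=\kappa^i\omega/n$. We consider only indices $i\ge0$ with $r_i\le1/\omega$; there are at most $1+\log n/\log\kappa$ of them. We write $\approx$ for equality up to
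\[
	O\bigl(\log n/\sqrt{\log\kappa}\bigr)+o(\log n),
\]
where the constant in the first term does not depend on $\kappa$. Let $A_i(u)=h_{r_{i-1}}(u)-h_{r_i}(u)$. The averages $h_r(u)$ are bounded continuous functions of the eigenvalues. So the covariance bound of Corollary \ref{cor_indep} holds for them under every weight.

\emph{One point.} By that bound and Lemma \ref{lem_meso}(ii), for large $n$,
\begin{align*}
	\var(h_{r_{i-1}}(u))-\var(h_{r_i}(u))&=\var(A_i(u))+2\cov(A_i(u),h_{r_i}(u))\\
	&=\frac{\log\kappa}{\pi^2\beta}+O\bigl(\sqrt{\log\kappa}\bigr).
\end{align*}
At the largest index, the variance is $o(\log n)$ by \eqref{crude}. Summing gives
\begin{equation}\label{one_point}
	\var(h_{r_i}(u))\approx\frac1{\pi^2\beta}\log\frac1{r_i}.
\end{equation}
Moreover,
\[
	|h(u)-h_{r_0}(u)|\le\#([u-r_0,u+r_0])\le2nr_0\Im s(u+ir_0).
\]
By \eqref{stieltjes} and Lemma \ref{lem_meso}(i), the right side has $L^2$ norm $O(\omega)=o(\sqrt{\log n})$. We may thus replace $h$ by $h_{r_0}$ in \eqref{cov_formula}.

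\emph{Two points.} If $i\ge1$ and $3r_i\le|u-v|$, Corollary \ref{cor_indep} gives
\begin{multline*}
	\cov(h_{r_{i-1}}(u),h_{r_{i-1}}(v))-\cov(h_{r_i}(u),h_{r_i}(v))\\
	=\cov(A_i(u),h_{r_{i-1}}(v))+\cov(h_{r_i}(u),A_i(v))=O\bigl(\sqrt{\log\kappa}\bigr).
\end{multline*}
Let $j$ be the largest of our indices with $3r_j\le|u-v|$, or $j=0$ if there is none. Summing over $i\le j$ gives
\[
	\cov(h(u),h(v))\approx\cov(h_{r_j}(u),h_{r_j}(v)).
\]
Either $|u-v|<3\kappa r_j$ or $r_j>1/(\kappa\omega)$. In the first case by \eqref{one_scale}, and in the second by \eqref{crude}, we have $\sd(h_{r_j}(u)-h_{r_j}(v))=O(\log(\kappa\omega))$. In both cases,
\[
	\log\frac1{r_j}=\log\frac1{|u-v|+1/n}+O(\log(\kappa\omega)).
\]
With \eqref{one_point}, this shows that
\[
	\cov(h(u),h(v))\approx\var(h_{r_j}(u))\approx\frac1{\pi^2\beta}\log\frac1{|u-v|+1/n}.
\]
Letting $n\to\infty$ and then $\kappa\to\infty$ proves \eqref{cov_formula}.

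\emph{Eigenvalues.} By (A2) and (A3), $\gamma_{k_i}\to E_i$. Together with Lemma \ref{lem_meso}(i), this gives
\[
	|\gamma_{k_i}-\gamma_{k_j}|+1/n=n^{\theta_{ij}-1+o(1)}.
\]
By \eqref{cov_formula}, $\sigma_{k_i}^2=(1+o(1))\log n/(\pi^2\beta)$, and Theorem \ref{thm_eig} applies with $\Lambda_{ij}=1-\theta_{ij}$. Put $t_i=\sigma_{k_i}/(n\rho(E_i))$. Lemma \ref{lem_meso}(i) gives
\[
	\cN(\gamma_{k_i}+\xi t_i)=k_i+(\xi+o(1))\,\sigma_{k_i}
\]
for each fixed $\xi$. Since $\cN$ is nondecreasing, it follows that
\[
	\frac{x_{k_i}-\gamma_{k_i}}{t_i}-\frac{\cN(x_{k_i})-k_i}{\sigma_{k_i}}\longrightarrow0
\]
in probability. This completes the proof.
\end{proof}

\appendix

\section{The Four Functions Theorem}\label{app_four}

The following theorem is due to Ahlswede and Daykin \cite{ad}. The version for product measures can be found in \cite{kr}. The operations $\vee$ and $\wedge$ are taken coordinatewise.

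\begin{theorem}[Ahlswede--Daykin]\label{four}
Let $\Omega$ be a finite product of copies of $\Z$ and $\R$, equipped with the product of the counting and Lebesgue measures. Suppose that measurable functions $f_1,\dots,f_4\ge0$ satisfy $f_1(x)f_2(y)\le f_3(x\vee y)f_4(x\wedge y)$ for all $x,y\in\Omega$. Then
\[
	\int f_1\int f_2\le\int f_3\int f_4 .
\]
\end{theorem}

\begin{corollary}[Holley \cite{ho}]\label{holley}
Let $P,Q$ be finitely supported probability measures on $\Z^d$ such that $P(x)Q(y)\le P(x\wedge y)Q(x\vee y)$ for all $x,y$. Then there is a coupling of $X\sim P$ and $Y\sim Q$ with $X\le Y$.
\end{corollary}

\begin{proof}
For an increasing set $A$, Theorem \ref{four} applied to $(P\one_A,Q,Q\one_A,P)$ gives $P(A)\le Q(A)$. Strassen's theorem provides the coupling.
\end{proof}

\section{Classical Limit Theorems}

We use the $L^1$ form of the Berry--Esseen theorem; see \cite[Chapter 4]{cgs}.

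\begin{theorem}[Esseen]\label{berry}
Let $Y_1,\dots,Y_\ell$ be independent and centered, with $v=\sum_i\var(Y_i)\in(0,\infty)$. Then, for an absolute constant $C$,
\[
	d_W\Bigl(\sum_iY_i,\sqrt v\,G\Bigr)\le\frac Cv\sum_i\E|Y_i|^3 .
\]
\end{theorem}

We also need two standard facts about log-concave laws on $\Z$. Our definition excludes gaps in the support.

\begin{theorem}[Bender \cite{be}]\label{bender}
Let $Y_n$ have log-concave laws on $\Z$. Suppose that $b_n\to\infty$ and that $(Y_n-a_n)/b_n\to N(0,1)$ in distribution. Then
\[
	\sup_k\Bigl|b_n\Prob[Y_n=k]-(2\pi)^{-1/2}e^{-(k-a_n)^2/2b_n^2}\Bigr|\longrightarrow0 .
\]
\end{theorem}

\begin{lemma}\label{lc_moment}
If $Y$ has a log-concave law $P$ on $\Z$ with finite variance, then $\|Y^\circ\|_3\le C(1+\sd(Y))$ for an absolute constant $C$.
\end{lemma}

\begin{proof}
Let $s=1+\sd(Y)$. By Chebyshev's inequality, there is $j_0$ with $|j_0-\E Y|<2s$ and $P(j_0)\ge1/(7s)$. There is also $j_1\in(j_0,j_0+15s]$ with $P(j_1)\le1/(14s)$. Log-concavity gives $P(j_1+i)\le s^{-1}2^{-i/(15s)}$ for all $i\ge0$. The left tail is bounded in the same way, and summing gives the claim.
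\end{proof}

\end{document}
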